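\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sg}{\nabla^{\mathrm s}}

\title{On Fisher information and Gaussian limits for diffusions observed at low frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a reversible reflected diffusion with smooth enough coefficients, observed at a fixed time distance on a smooth domain of any dimension, is globally asymptotically equivalent in Le Cam's sense to a Gaussian experiment. We also prove a Bernstein--von Mises theorem, which gives efficient inference for every smooth functional with a finite information bound. Both results rest on an inversion of the Fisher information up to the boundary. We then describe which averages of the diffusivity can be estimated at rate $N^{-1/2}$. The answer involves the umbilic points of the boundary: the mean diffusivity can be so estimated on a solid torus, but on no positively curved convex body in $\R^3$.
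\end{abstract}

\section{Introduction}

We take up the statistical model of Nickl \cite{N} and of Alberti, Barnes, Jambhale and Nickl \cite{ABJN}, and first describe it in a somewhat wider form. Let $\cO\subset\R^d$, $d\ge1$, be a bounded connected open set of volume one, with smooth boundary and inward unit normal $\nu$. Given a field $a$ of positive definite matrices and a potential $U$, put
\[
\cL u=\frac1m\nabla\cdot(ma\nabla u),\qquad m=\frac{e^{-U}}{\int_\cO e^{-U}},
\]
with the boundary condition $n\cdot\nabla u=0$, where $n=a\nu/|a\nu|$. This operator generates the reflected diffusion (see \cite{LS})
\begin{equation}\label{eq:SDE}
dX_t=b(X_t)\,dt+\sqrt{2a(X_t)}\,dW_t+n(X_t)\,dL_t,\qquad b=\nabla\cdot a-a\nabla U,
\end{equation}
where $L_t$ is a boundary local time. The process is reversible with invariant density $m$. We observe $X^{(N)}=(X_0,X_D,\dots,X_{ND})$ with $X_0\sim m$, and $D>0$ stays fixed as $N\to\infty$. The choice $a=f\,\Id$, $U=0$ gives the model of \cite{N,ABJN,GW}. For $d=1$ we obtain the model with unknown drift and volatility of \cite{GHR,NS}.

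The existing theory for such data is mostly about rates. For $d=1$, minimax rates were found in \cite{GHR}, and \cite{NS} showed that posterior distributions attain them. For $d\ge2$, posterior consistency was proved in \cite{N}, and \cite{ABJN} obtained algebraic rates on every smooth convex domain when $f$ is known near the boundary. Algorithms for computing the posterior are given in \cite{GW}.

Rates do not tell us whether posterior credible sets are confidence sets, or what the smallest attainable variance is, or whether the data can be replaced by a simpler Gaussian model. For a continuously observed path these questions are treated in \cite{DR,NR,GR}, where Girsanov's theorem provides an explicit likelihood. At low frequency the closest result is due to Wang \cite{W}, who proved local asymptotic normality for $d=1$ and $a=1$. He left open the range and the mapping properties of the information operator, which he identified as the missing step towards efficiency bounds and a Bernstein--von Mises theorem. Such theorems hold in some non-linear inverse problems \cite{N20,MNP}. However, for the steady state counterpart of the present problem, Nickl and Paternain \cite{NP} showed that even smooth, compactly supported averages of $f$ can have an infinite information bound.

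We show here that no such degeneracy occurs in the interior of $\cO$ for low frequency diffusion data, and we answer the three questions above in every dimension. The domain need not be convex, and the coefficients need not be known near $\partial\cO$. To our knowledge the results are new already for $d=1$. The geometry of $\cO$, which entered \cite{N} through the hot spots conjecture and was removed in \cite{ABJN}, does play a role at this finer level, through the curvature of $\partial\cO$.

\section{Main results}

We write $H^t$ and $C^k$ for the Sobolev spaces on $\cO$ and the spaces $C^k(\overline\cO)$, whether scalar, vector or matrix valued. For $t>0$, $H^{-t}$ is the dual of $H^t_0$. We fix $\sigma=(d+1)/2$, so that $H^\sigma\subset C^0$. For symmetric matrices $\Psi:A=\tr(\Psi A)$. The symmetrised tensor product is $\odot$, and $\sg\xi$ is the symmetric part of the derivative of a vector field $\xi$.

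The parameter is $\theta=(B,U)$, where $a=a_{\min}\Id+e^B$ for a known $a_{\min}\ge0$. In the \emph{isotropic model} $B(x)$ is a multiple of the identity, so that $a=f\,\Id$. In the \emph{anisotropic model} $B(x)$ is any symmetric matrix. In either model $U$ is known to be zero, or is unknown with $\int U=0$. Parameters and directions $h=(\dot B,\dot U)$ always obey the constraints of the chosen model, and a dot denotes the derivative in direction $h$.

Let $p_\theta(x,y)$ be the transition density at time $D$ and $\mathbb P_\theta$ the law of the data. The Fisher information is the quadratic form
\[
\|h\|_{I(\theta)}^2=\int_\cO\int_\cO\frac{\dot p_\theta(x,y)^2}{p_\theta(x,y)}\,m(x)\,dy\,dx .
\]
Although $p_\theta$ is a heat kernel, the information loses only finitely many derivatives.

\begin{thm}\label{thm:info}
For $\theta\in C^9$ there are $c,C>0$ such that, for all continuous $h=(\dot B,\dot U)$,
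\[
c\,\big(\|\dot B\|_{H^{-4}}+\|\dot U\|_{L^2}\big)\le\|h\|_{I(\theta)}\le C\|h\|_{L^2}.
\]
The constant $c$ can be chosen uniformly over compact subsets of $C^9$.
\end{thm}

For the statistical results, fix numbers $\beta,\gamma$ and integers $K=K_N$ with
\begin{equation}\label{eq:exponents}
\beta>6d+15,\qquad 5d+14\le\gamma<\beta-d-1,\qquad K\simeq N^{d/(2\gamma)}.
\end{equation}
Let $(\phi_k)_{k\ge1}$ be an orthonormal basis of the $L^2$ parameters such that, on its linear span,
\[
\|h\|_t^2:=\sum_kk^{2t/d}\langle h,\phi_k\rangle_{L^2}^2\simeq\|h\|^2_{H^t},\qquad0\le t\le\beta .
\]
For $R>0$ let $\Theta=\{\theta:\|\theta\|_\beta\le R\}$. One example is the basis that diagonalises the $H^\beta$ inner product. Then $\Theta$ is a ball of $H^\beta$, for an equivalent norm, with no restriction at the boundary. Another is the Neumann eigenbasis of the Laplacian, for which $\|\theta\|_\beta<\infty$ whenever $\theta\in H^\beta$ is constant near $\partial\cO$, as in \cite{N,ABJN}.

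We identify $E_K=\operatorname{span}(\phi_1,\dots,\phi_K)$ with $\R^K$. We write $\theta_K$ for the projection of $\theta$ onto $E_K$, and $I_K(\theta)$ for the matrix of $\|\cdot\|^2_{I(\theta)}$ on $E_K$.

\begin{thm}\label{thm:lecam}
The Le Cam distance between the experiment of observing $X^{(N)}$, with $\theta\in\Theta$, and the experiment
\begin{equation}\label{eq:normal}
\big\{\cN\big(\theta_K,(NI_K(\theta_K))^{-1}\big):\theta\in\Theta\big\}
\end{equation}
tends to zero as $N\to\infty$. If $U=0$ is known, the same holds with \eqref{eq:normal} replaced by the observation of
\begin{equation}\label{eq:wn}
2\sqrt{p_\theta}+N^{-1/2}\,\mathbb W,\qquad\theta\in\Theta,
\end{equation}
where $\mathbb W$ is Gaussian white noise on $\cO\times\cO$.
\end{thm}

The Le Cam distance is recalled in Appendix~\ref{app:lecam}. The theorem says that every decision problem with bounded loss has the same asymptotic risks for the diffusion data as for the Gaussian model. It is a counterpart of Nussbaum's theorem for density estimation \cite{Nu}. The statement is global: $\Theta$ does not shrink with $N$.

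We turn to the Bayesian approach. For $2d+10\le s\le\gamma-1-d/2$, let the prior $\Pi$ be the law of
\[
\theta=\frac1{\sqrt{K\log N}}\sum_{k\le K}k^{-s/d}g_k\phi_k,\qquad g_k\ \text{i.i.d. }\cN(0,1),
\]
and let $\Lambda_N$ be its precision matrix. For the largest admissible $s$ we have $K\simeq N^{d/(2s+2+d)}$, the truncation level in \cite{ABJN}. Compared with the prior used there, the scaling has an extra logarithm and there is no cut-off near $\partial\cO$. The posterior is
\[
d\Pi(\theta\,|\,X^{(N)})\propto e^{\ell_N(\theta)}d\Pi(\theta),\qquad \ell_N(\theta)=\sum_{i=1}^N\log p_\theta(X_{(i-1)D},X_{iD}),
\]
and $\bar\theta_N$ is its mean.

Let $F$ be a real functional which is twice continuously differentiable on an $H^\sigma$-neighbourhood of $\theta$. Its \emph{information bound} is
\[
V_\theta(F)=\sup_{h\in H^\sigma,\ h\ne0}\frac{(DF(\theta)h)^2}{\|h\|^2_{I(\theta)}},
\]
and we call $F$ \emph{regular at $\theta$} if $V_\theta(F)<\infty$. The model is locally asymptotically normal, by Lemma~\ref{lem:analytic} and the martingale central limit theorem, as in \cite{W}. Hence $V_\theta(F)$ is the optimal asymptotic variance in the sense of the convolution theorem. If it is infinite, no estimator of $F$ is $\sqrt N$-consistent uniformly near $\theta$; see \cite[Ch.~25]{vdV} and \cite{NP}.

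\begin{thm}\label{thm:bvm}
Let the data be generated by $\theta_*\in\Theta$ and put $I_K=I_K((\theta_*)_K)$. The following hold as $N\to\infty$, where limits of posterior quantities are in $\mathbb P_{\theta_*}$-probability.
\begin{enumerate}
\item[(i)] $\big\|\Pi(\cdot\,|\,X^{(N)})-\cN\big(\bar\theta_N,(NI_K+\Lambda_N)^{-1}\big)\big\|_{TV}\to0$.
\item[(ii)] For every $F$ that is regular at $\theta_*$, the posterior law of $\sqrt N(F(\theta)-F(\bar\theta_N))$ and the sampling law of $\sqrt N(F(\bar\theta_N)-F(\theta_*))$ both converge weakly to $\cN(0,V_{\theta_*}(F))$.
\item[(iii)] For $t>4+d/2$, the posterior law of $\sqrt N(\theta-\bar\theta_N)$ and the sampling law of $\sqrt N(\bar\theta_N-\theta_*)$ both converge weakly in $H^{-t}$ to the centred Gaussian measure whose marginals are given by (ii).
\item[(iv)] If $s<\gamma-d-4$, then $\Lambda_N$ can be omitted in (i). Moreover, for $0<\alpha<1$, the sup-norm ball around $\bar\theta_N$ of posterior mass $1-\alpha$ contains $\theta_*$ with probability tending to $1-\alpha$.
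\end{enumerate}
\end{thm}

So a single prior is efficient for all regular functionals at once. The smoothness required in \eqref{eq:exponents} is high, and we do not claim that it is sharp. The prior undersmooths the truth, and we do not address adaptation.

It remains to say which functionals are regular. By Theorem~\ref{thm:info}, the averages of $a$, $b$ and $U$ against $C_c^\infty$ test functions are. If $B$ is held fixed, the same theorem shows that the information operator is an isomorphism of the mean zero functions in $L^2$. In the model of \cite{W}, where $b=-U'$, it follows that for smooth $b$ the functional $\int\psi b$ is regular exactly when $\psi\in H^1_0$.

For the diffusivity the answer is more delicate. In the isotropic and the anisotropic model, respectively, consider
\[
F_\psi(\theta)=\int_\cO\psi f\,m,\qquad F_\Psi(\theta)=\int_\cO(\Psi:a)\,m,
\]
with $\psi$ scalar and $\Psi$ symmetric. Near $\partial\cO$ we use the coordinates
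\begin{equation}\label{eq:collar}
x=z(y)+t\,n(z(y)),\qquad y\in\R^{d-1},\ t\ge0,
\end{equation}
where $z(\cdot)$ is a smooth local parametrisation of $\partial\cO$. The indices $i,j$ refer to $y$, the indices $\alpha,\alpha'$ refer to all of $(y,t)$, and $\Psi_{\alpha\alpha'}=\partial_\alpha x\cdot\Psi\,\partial_{\alpha'}x$. Let $\II$ be the second fundamental form of $\partial\cO$, taken to be positive for a ball.

\begin{thm}\label{thm:range}
Let $\theta\in C^\infty$.
\begin{enumerate}
\item[(i)] Let $\psi,\Psi\in L^2$ have compact support in $\cO$. Then $F_\psi$ is regular if and only if $\psi\in H^1$, and $F_\Psi$ is regular if and only if $\Psi=\Psi_0+\sg\xi$ for some $\Psi_0,\xi\in H^2$.
\item[(ii)] Let $\Psi\in C^\infty$. Then $F_\Psi$ is regular if and only if
\begin{equation}\label{eq:bc}
\Psi_{ti}=\Psi_{tt}=\partial_t\Psi_{tt}=\partial_t\Psi_{ij}=0\qquad\text{on }\partial\cO .
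\end{equation}
\item[(iii)] Let $d\ge2$ and $\psi\in C^\infty$. Consider the equations
\begin{equation}\label{eq:T}
\psi=\tr T,\qquad\partial_\nu\psi=2\,\II:T\qquad\text{on }\partial\cO
\end{equation}
for a symmetric tensor field $T$ on $\partial\cO$. If they have a smooth solution, then $F_\psi$ is regular. If $F_\psi$ is regular, then they have a solution in $H^{1/2}(\partial\cO)$.
\end{enumerate}
\end{thm}

For $d=1$ the two models coincide, and \eqref{eq:bc} says that $\psi=\psi'=0$ at both endpoints. For $d\ge2$ let $\kappa=\tr\II/(d-1)$ be the mean curvature and $\II^\circ$ the trace-free part of $\II$. A boundary point is \emph{umbilic} if $\II^\circ$ vanishes there; for $d=2$ every boundary point is. For $d=3$ an umbilic point is \emph{non-degenerate} if $\II^\circ$ vanishes there transversally.

\begin{cor}\label{cor:umbilic}
In the isotropic model let $\theta,\psi\in C^\infty$. If $d\in\{2,3\}$ and $F_\psi$ is regular, then
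\[
\partial_\nu\psi=2\kappa\psi\quad\text{at every umbilic point of }\partial\cO .
\]
The converse holds if $d=2$, if $\cO$ is a ball, or if $d=3$ and all umbilic points are non-degenerate. If $d\ge3$ and there are no umbilic points, then $F_\psi$ is regular for every $\psi\in C^\infty$.
\end{cor}

Take $U=0$ and $\psi=1$. The mean diffusivity $\int_\cO f$ is not regular on any interval or planar domain. Nor is it regular on a positively curved convex body in $\R^3$, whose boundary has an umbilic point by the Poincar\'e--Hopf theorem. A torus of revolution has no umbilic points, so on the solid torus Theorem~\ref{thm:bvm} gives an efficient $\sqrt N$-consistent estimator of $\int_\cO f$.

\section{Proofs}

The stability estimate of \cite{ABJN}, which builds on \cite{Al}, uses finitely many eigenfunctions whose gradients have no common zero in a given compact set. We use their second derivatives as well. The linearised problem can then be solved by pointwise linear algebra, by the device that Nash introduced for isometric embeddings \cite{Nash}. Related uses of second derivatives appear in \cite{WZ} for heat kernels on closed manifolds and in \cite{BU} for inverse problems with internal data. In our setting the linear system degenerates at $\partial\cO$, and the main analytic task is to resolve this degeneracy.

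Let $\theta\in C^9$ and $A=ma$. The operator $-\cL$ is self-adjoint in $L^2(m)$, with domain $\cD=\{v\in H^2:n\cdot\nabla v=0\text{ on }\partial\cO\}$. It has an orthonormal eigenbasis $e_0=1,e_1,\dots$, with eigenvalues $0=\lambda_0<\lambda_1\le\dots$ and $\lambda_k\simeq k^{2/d}$. On $\cD$ we have $\|v\|^2_{H^2}\simeq\sum_k(1+\lambda_k)^2\langle v,e_k\rangle_m^2$.

Put $\cR=(1-\cL)^{-1}$. Choose exponents $2=q_1\le\dots\le q_{n_0}=q$ with $d<q<\infty$ and $W^{1,q_j}\subset L^{q_{j+1}}$. By Appendix~\ref{app:elliptic}, each map $\cR:L^{q_j}\to W^{1,q_j}$ is bounded, and its range is dense because $L^{q_j}$ is dense in $(W^{1,q_j'})^*$. Therefore, with $\delta=1-d/q$,
\begin{equation}\label{eq:smoothing}
\cR^{n_0}:L^2\to W^{1,q}\subset C^{0,\delta}\quad\text{is bounded, with range dense in }W^{1,q}.
\end{equation}
Since $e_k=(1+\lambda_k)\cR e_k$, the Schauder estimates give
\begin{equation}\label{eq:ek}
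\|e_k\|_{C^{9,\delta}}\lesssim(1+\lambda_k)^{n_0+5}.
\end{equation}

\subsection{The Fisher information in terms of eigenfunctions}

Differentiability of $p_\theta$ was proved in \cite{W} for the drift when $d=1$, and in \cite{GW} for $f$ when $d\le3$. The following argument works in every dimension. For $\theta$ that is only continuous, $\cL$ is defined by its Dirichlet form.

\begin{lem}\label{lem:analytic}
The map $\theta\mapsto\log p_\theta\in C(\overline\cO\times\overline\cO)$ is real analytic on a $C^0$-neighbourhood of each $\theta\in C^9$, and it is injective on $C^9$.
\end{lem}

\begin{proof}
For complex continuous $(A,m)$ uniformly close to the given real pair, define
\[
\langle\mathcal T_zu,v\rangle=\int_\cO(\nabla v\cdot A\nabla u+z\,muv),\qquad\cR_zg=\mathcal T_z^{-1}(mg).
\]
On the contour $\mathcal C=\{1+re^{\pm2\pi i/3}:r\ge0\}$ we have $|\langle\mathcal T_zu,\bar u\rangle|\gtrsim\|\nabla u\|_{L^2}^2+|z|\|u\|_{L^2}^2$. This is clear for the real pair and survives small perturbations. By the Lax--Milgram lemma, $\cR_z$ is holomorphic in $(A,m)$ and is $O(1/|z|)$ as an operator on $L^2$. Hence
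\[
\mathcal M=\frac1{2\pi i}\int_{\mathcal C}(1-z)^{2n_0}e^{Dz}\cR_z\,dz
\]
is holomorphic too. For real coefficients $\cR_z=(z-\cL)^{-1}$, and so $e^{D\cL}=\cR^{n_0}\mathcal M\cR^{n_0}$.

By a Neumann series, $\mathcal T_1:W^{1,q_j}\to(W^{1,q'_j})^*$ has a holomorphic inverse for each $j\le n_0$. So the operator \eqref{eq:smoothing} is holomorphic in $(A,m)$. Write $\cR^{n_0}g(x)=\int r_x\,g\,m$. Then $(x\mapsto r_x)\in C(\overline\cO,L^2)$ is holomorphic in $(A,m)$. For real coefficients, self-adjointness gives
\[
p_\theta(x,y)=m(y)\int_\cO r_y\,(\mathcal Mr_x)\,m .
\]
Since $(A,m)$ is analytic in $\theta$ and $p_\theta>0$, the first claim follows.

Injectivity is classical (cf.\ \cite{HS}). The kernel $p_\theta$ determines its invariant density $m$, hence $U$. It then determines $\cL=D^{-1}\log e^{D\cL}$ by the spectral theorem in $L^2(m)$, hence $a$.
\end{proof}

Put
\[
[\dot A]_k=\sup\Big\{\int_\cO\nabla v\cdot\dot A\nabla e_k:\ v\in\cD,\ \|v\|_{H^2}\le1\Big\}.
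\]
The first inequality below is a linearised, weak-norm version of Lemma 3.1 in \cite{ABJN}.

\begin{lem}\label{lem:twosided}
There are constants $C_k$ and $C$ such that, for all continuous $h$ and all $k$,
\[
\|\dot m\|_{L^2}+[\dot A]_k\le C_k\|h\|_{I(\theta)},\qquad
\|h\|^2_{I(\theta)}\le C\Big(\|\dot m\|^2_{L^2}+\sum_ke^{-D\lambda_k}[\dot A]_k^2\Big).
\]
\end{lem}

\begin{proof}
Let $\dot A_{kl}=\int\nabla e_l\cdot\dot A\nabla e_k$ and $\dot m_{kl}=\int\dot m\,e_ke_l$. Differentiating $\cR_z=\mathcal T_z^{-1}m$ gives
\[
\langle\dot\cR_ze_k,e_l\rangle_m=\frac{\dot m_{kl}}{z+\lambda_l}-\frac{\dot A_{kl}+z\dot m_{kl}}{(z+\lambda_k)(z+\lambda_l)}=\frac{\lambda_k\dot m_{kl}-\dot A_{kl}}{(z+\lambda_k)(z+\lambda_l)}.
\]
Integrating against $e^{Dz}$ over $\mathcal C$ yields the matrix of the operator with kernel $\dot p_\theta$. As $p_\theta$ and $m$ are bounded above and below,
\begin{equation}\label{eq:HS}
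\|h\|^2_{I(\theta)}\simeq\sum_{k,l\ge0}b_{kl}^2(\lambda_k\dot m_{kl}-\dot A_{kl})^2,\qquad b_{kl}=\int_0^De^{-t\lambda_k-(D-t)\lambda_l}dt .
\end{equation}
We also have
\[
[\dot A]_k^2\simeq\sum_l(1+\lambda_l)^{-2}\dot A_{kl}^2,\qquad\sum_l\dot m_{kl}^2\lesssim\|e_k\|^2_\infty\|\dot m\|^2_{L^2}.
\]

The terms with $l=0$ in \eqref{eq:HS} are $(1-e^{-D\lambda_k})^2(\int\dot m\,e_k)^2$. Since $\int\dot m=0$, this gives $\|\dot m\|_{L^2}\lesssim\|h\|_{I(\theta)}$. Now fix $k$, use $b_{kl}\gtrsim e^{-D\lambda_k}/(1+\lambda_l)$, and sum over $l$. This proves the first inequality.

For the second, note that $b_{kl}$, $\dot A_{kl}$ and $\dot m_{kl}$ are symmetric in $k,l$. So the sum in \eqref{eq:HS} is at most
\[
4\sum_k\sum_{l\ge k}(1+\lambda_l)^2b_{kl}^2\big(\dot m_{kl}^2+(1+\lambda_l)^{-2}\dot A^2_{kl}\big).
\]
For $l\ge k$ we have $(1+\lambda_l)b_{kl}\le(1+D+D\lambda_k)e^{-D\lambda_k}$, and \eqref{eq:ek} finishes the proof.
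\end{proof}

\subsection{Proof of Theorem \ref{thm:info}}

\subsubsection{Derivatives of eigenfunctions at the boundary}

Let $\cD_2$ be the space of $u\in C^5$ such that $u$ and $\cL u$ both satisfy the boundary condition. It contains every $e_k$.

\begin{lem}\label{lem:dense}
Every $u\in\cD_2$ is a $C^4$-limit of finite linear combinations of the $e_k$.
\end{lem}

\begin{proof}
The span of the $e_k$ is invariant under $\cR$ and dense in $L^2$. By \eqref{eq:smoothing} it is dense in $W^{1,q}$. Now $u=\cR^2w$ with $w=(1-\cL)^2u\in C^1$, and $\cR^2:C^{0,\delta}\to C^{4,\delta}$ is bounded.
\end{proof}

We work in the $C^9$ coordinates \eqref{eq:collar}. Subscripts on scalar functions $u$ denote partial derivatives, and repeated indices $i,j$ are summed. The boundary condition reads $u_t=0$ at $t=0$.

In these coordinates $\cL$ has $C^7$ coefficients. The coefficient of $u_{tt}$ is positive. The coefficient of $u_{ti}$ is $2\nabla t\cdot a\nabla y_i$. It vanishes at $t=0$, because there $a\nabla t$ is parallel to $n=\partial_tx$. So if $u_t(y,0)\equiv0$, the only third derivative that occurs in $(\cL u)_t(y,0)$ is $u_{ttt}$, and the two conditions defining $\cD_2$ take the form
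\begin{equation}\label{eq:compat}
u_t=0,\quad u_{ttt}=Qu\quad\text{at }t=0,\qquad Qu:=c(y)u_{tt}+c^{ij}(y)u_{ij}+c^i(y)u_i ,
\end{equation}
with coefficients $c,c^{ij},c^i\in C^6$. For $u\in\cD_2$ and $t>0$ define
\[
\cJ u=\Big((u_i)_i,\ (u_{ij})_{i\le j},\ u_{tt},\ (t^{-1}u_{ti})_i,\ t^{-3}\big(u_t-tu_{tt}+\tfrac12t^2Qu\big)\Big)\in\R^{d'},\qquad d'=\frac{d(d+3)}2 .
\]
At each point with $t>0$ this is an invertible linear function of the first and second derivatives of $u$.

By \eqref{eq:compat}, $u_{ti}$ vanishes at $t=0$, and so do $u_t-tu_{tt}+\frac12t^2Qu$ and its first two $t$-derivatives. By Taylor's formula $\cJ u$ extends continuously to $t=0$, where
\begin{equation}\label{eq:Jzero}
\cJ u=\big(u_i,\ u_{ij},\ u_{tt},\ u_{tti},\ -\tfrac13u_{tttt}+\tfrac12(Qu)_t\big).
\end{equation}
For $u=e_k$ the numerators are $C^6$, so $\cJ e_k$ is $C^3$ up to the boundary. Near an interior point we simply put $\cJ u=(\nabla u,\nabla^2u)\in\R^{d'}$ in Cartesian coordinates.

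\begin{lem}\label{lem:jets}
Every $x_0\in\overline\cO$ has a neighbourhood in $\overline\cO$ on which some fixed $d'$ of the vectors $\cJ e_k$ form a basis of $\R^{d'}$.
\end{lem}

\begin{proof}
The map $u\mapsto\cJ u(x_0)$ is continuous on $\cD_2$ for the $C^4$ norm. By Lemma~\ref{lem:dense} and the continuity of $\cJ e_k$, it suffices to show that this map is onto. For interior $x_0$ this is clear, since $C_c^\infty\subset\cD_2$.

Let $x_0\in\partial\cO$. Take $w=w_0(y)+t^2w_2(y)+t^4w_4(y)$ with $w_0,w_2,w_4\in C_c^\infty$, and a cut-off $\chi(t)$ equal to one near $0$. The function
\[
u=\chi(t)\big(w+\tfrac16t^3\,(Qw)(y,0)\big)
\]
satisfies \eqref{eq:compat}, so it lies in $\cD_2$. The first four blocks of \eqref{eq:Jzero} are $\partial_iw_0$, $\partial_{ij}w_0$, $2w_2$ and $2\partial_iw_2$. The last entry is $-8w_4$ plus terms that do not involve $w_4$. All of these can be prescribed at $x_0$.
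\end{proof}

\subsubsection{Solving the linearised problem}

\begin{lem}\label{lem:nash}
(i) There is $k_0$ such that every symmetric $\Psi\in H^4_0$ can be written as
\[
\Psi=\sum_{k\le k_0}\nabla e_k\odot\nabla v_k,\qquad v_k\in H^2_0,\quad\|v_k\|_{H^2}\lesssim\|\Psi\|_{H^4}.
\]
(ii) If $\Psi,\xi\in H^2$ have compact support, then $\Psi+\sg\xi$ is a finite sum $\sum_k\nabla e_k\odot\nabla v_k$ with $v_k\in H_0^2$.
\end{lem}

\begin{proof}
In any coordinate system, consider the pointwise linear equations
\begin{equation}\label{eq:nash}
\sum_kv_k\,\partial_\alpha e_k=\xi_\alpha,\qquad\sum_kv_k\,\partial_{\alpha\alpha'}e_k=-\Psi_{\alpha\alpha'}.
\end{equation}
Differentiating the first and inserting the second gives
\[
\sum_k\partial_\alpha e_k\,\partial_{\alpha'}v_k=\Psi_{\alpha\alpha'}+\partial_{\alpha'}\xi_\alpha .
\]
When $\xi=0$ this conclusion is an identity of tensors, so it does not depend on the coordinates.

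Near an interior point, Lemma~\ref{lem:jets} lets us solve \eqref{eq:nash} by applying a $C^2$ matrix to $(\xi,\Psi)$. A partition of unity proves (ii).

For (i) take $\xi=0$. By density and a partition of unity, we may assume that $\Psi\in C_c^\infty(\cO)$ is supported in a fixed compact subset of one of finitely many neighbourhoods from Lemma~\ref{lem:jets}. Only boundary neighbourhoods remain to be treated. There \eqref{eq:nash} is equivalent to
\[
\sum_kv_k\,\cJ e_k=-\Big(0,\ \Psi_{ij},\ \Psi_{tt},\ t^{-1}\Psi_{ti},\ -t^{-2}\Psi_{tt}+\tfrac12t^{-1}(c\Psi_{tt}+c^{ij}\Psi_{ij})\Big).
\]
We solve this by applying a matrix which is $C^2$ up to the boundary. By Hardy's inequality $\|t^{-r}g\|_{L^2}\lesssim\|\partial_t^rg\|_{L^2}$, $r\le4$, the right hand side has $H^2$ norm at most a constant times $\|\Psi\|_{H^4}$.
\end{proof}

\subsubsection{Completion of the proof of Theorem \ref{thm:info}}

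The upper bound follows from Lemma~\ref{lem:twosided} and \eqref{eq:ek}, since $[\dot A]_k\lesssim\|e_k\|_{C^1}\|\dot A\|_{L^2}$.

For the lower bound, Lemmas \ref{lem:nash} and \ref{lem:twosided} give, for $\Psi\in H_0^4$,
\[
\Big|\int_\cO\Psi:\dot A\Big|\le\sum_{k\le k_0}[\dot A]_k\|v_k\|_{H^2}\lesssim\|h\|_{I(\theta)}\|\Psi\|_{H^4}.
\]
Thus $\|\dot A\|_{H^{-4}}+\|\dot m\|_{L^2}\lesssim\|h\|_{I(\theta)}$. Now
\[
\dot U=-\frac{\dot m}m+\int_\cO\frac{\dot m}m,\qquad\dot B=(D\exp_B)^{-1}\frac{\dot A-\dot m\,a}m .
\]
The derivative of the exponential map is invertible on symmetric matrices, and multiplication by $C^4$ functions is bounded on $H^{-4}$. This proves the lower bound.

For uniformity it suffices to show that, if $\theta^{(r)}\to\theta$ in $C^9$, the constants above stay bounded along a subsequence. The eigenvalues converge by the min-max principle, and \eqref{eq:ek} holds uniformly in $r$. So along a subsequence each $e_k^{(r)}$ converges in $C^9$, and the limits form an orthonormal eigenbasis for $\theta$. Apply Lemma~\ref{lem:jets} to this basis. The charts \eqref{eq:collar} converge in $C^9$ and the vectors $\cJ e_k^{(r)}$ converge in $C^2$. Hence for large $r$ the same partition of unity and the same indices $k$ can be used in Lemma~\ref{lem:nash}, with bounded constants. The finitely many constants $C_k$, $k\le k_0$, also stay bounded, as the proof of Lemma~\ref{lem:twosided} shows. \qed

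\subsection{Quadratic approximation of the likelihood}\label{sec:quad}

Quadratic expansions in growing dimension are a familiar route to Gaussian approximations; see \cite{PS,GaW}. Here Theorem~\ref{thm:info} supplies the curvature they need. Put $J=K^{1/d}$, so that $\sqrt N\simeq J^\gamma$, and
\[
s_0=2d+10,\qquad\omega=\sigma+4=\frac{d+9}2 .
\]
Fix $R'\ge R+1$, and let $\mathcal K=\{\theta:\|\theta\|_{s_0}\le R'\}$ and $\cS=\mathcal K\cap E_K$. The set $\mathcal K$ is convex and compact in $C^9$. By Lemma~\ref{lem:analytic}, $\log p_\theta$ and its first three $\theta$-derivatives are bounded on $\mathcal K$. In particular Doeblin's condition holds uniformly, so the chains are geometrically ergodic uniformly in $\theta\in\mathcal K$ and in the starting point.

For $\theta\in\Theta$ we have
\begin{equation}\label{eq:bias}
\sqrt N\|\theta-\theta_K\|_\sigma\lesssim J^{\gamma+\sigma-\beta}=o(K^{-1/2}).
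\end{equation}
The Kullback--Leibler divergence between $\mathbb P_\theta$ and $\mathbb P_{\theta_K}$ is $O(N\|\theta-\theta_K\|_\infty^2)$. So their total variation distance tends to zero uniformly on $\Theta$, and the same is true in the model \eqref{eq:wn}. We may therefore assume that the data come from some $\theta_0\in\Theta\cap E_K$. All constants, the symbols $O_P$ and $o_P$, and the phrase `with high probability' (that is, with probability tending to one) will be uniform in $\theta_0$. We write $\|\cdot\|_I=\|\cdot\|_{I(\theta_0)}$ and $I_K=I_K(\theta_0)$.

Theorem~\ref{thm:info} and interpolation between $H^{-4}$ and $H^{s_0}$ give
\begin{equation}\label{eq:interp}
\|h\|_\sigma\lesssim\|h\|_I^{\vartheta}\,\|h\|_{s_0}^{1-\vartheta},\qquad\vartheta=\frac{s_0-\sigma}{s_0+4}>\frac23,\qquad h\in E_K .
\end{equation}
On $E_K$ we have $\|h\|_t\le J^{t-\sigma}\|h\|_\sigma$ for $t\ge\sigma$. Inserting this in \eqref{eq:interp} yields
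\begin{equation}\label{eq:sieve}
\|h\|_\sigma\lesssim J^\omega\|h\|_I,\qquad\|h\|_t\lesssim J^{t+4}\|h\|_I,\qquad h\in E_K,\ t\ge\sigma .
\end{equation}
Moreover $\big|\|h\|^2_{I(\theta)}-\|h\|^2_I\big|\lesssim\|\theta-\theta_0\|_\infty\|h\|_\infty^2$ for $\theta\in\mathcal K$, and so
\begin{equation}\label{eq:lip}
\|h\|^2_{I(\theta)}=\big(1+O(J^{2\omega}\|\theta-\theta_0\|_\sigma)\big)\|h\|^2_I,\qquad h\in E_K,\ \theta\in\mathcal K .
\end{equation}

We use the sequences
\[
r_N=\sqrt K\log N,\qquad\varepsilon_N=\frac{J^\omega r_N}{\sqrt N},\qquad\delta_N=N\varepsilon_N^3,\qquad\tau_N=\frac1{K\log^2N}.
\]
Since $\gamma\ge5d+14$,
\begin{equation}\label{eq:delta}
\delta_N\simeq J^{3d+27/2-\gamma}\log^3N=o(\tau_N^2).
\end{equation}
On $E_K$ we introduce the standardised parameter and the standardised score
\[
u=\sqrt N\,I_K^{1/2}(\theta-\theta_0),\qquad Y_N=N^{-1/2}I_K^{-1/2}\nabla\ell_N(\theta_0),
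\]
and we let $\cA=\{\theta\in E_K:|u|\le r_N\}$. By \eqref{eq:sieve}, on $\cA$ we have $\|\theta-\theta_0\|_\sigma\lesssim\varepsilon_N$ and $\|\theta-\theta_0\|_{s_0}=o(1)$. So $\cA\subset\cS$ for large $N$.

The rest of this subsection applies both to the diffusion data and, when $U=0$, to \eqref{eq:wn}. In the latter case $\ell_N$ denotes the Gaussian log-likelihood. Since $m=1$, the Fisher information of \eqref{eq:wn} is again $\|\cdot\|_{I(\theta)}^2$. In both cases $Y_N$ is centred with covariance $\Id$, so $|Y_N|=O_P(\sqrt K)$.

\begin{prop}\label{prop:quad}
With high probability,
\begin{align}
\big|\ell_N(\theta)-\ell_N(\theta_0)-u\cdot Y_N+\tfrac12|u|^2\big|&\lesssim\delta_N&&\text{for all }\theta\in\cA,\label{eq:local}\\
\ell_N(\theta)-\ell_N(\theta_0)&\le-r_N^2/8&&\text{for all }\theta\in\cS\setminus\cA.\label{eq:global}
\end{align}
\end{prop}

\begin{proof}
Write $h=\theta-\theta_0$, and let $\Delta_N(\theta)$ be the left hand side of \eqref{eq:local}. We first establish two facts:
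\begin{enumerate}
\item[(a)] $\Delta_N(\theta)\le CN\|h\|_\sigma^3+O_P(K\sqrt N)\|h\|_\sigma^2$, uniformly on $\cS$;
\item[(b)] for each $c_0>0$ there is $c_1>0$ such that, with high probability, $\ell_N(\theta)-\ell_N(\theta_0)\le-c_1N$ for all $\theta\in\cS$ with $\|h\|_\sigma\ge c_0$.
\end{enumerate}

Consider the diffusion data. The Hessian $D^2\ell_N(\theta_0)$ has mean $-N\|\cdot\|_I^2$. In a $\|\cdot\|_\sigma$-orthonormal basis of $E_K$, each of its $K^2$ entries has variance $O(N)$, by geometric ergodicity. So (a) follows from Taylor's formula. Next, $\{\log p_\theta:\theta\in\mathcal K\}$ is compact in the sup-norm. A finite net and Chebyshev's inequality show that $N^{-1}(\ell_N(\theta)-\ell_N(\theta_0))$ differs from its mean by $o_P(1)$, uniformly on $\mathcal K$. The mean is continuous on $\mathcal K\times\mathcal K$, and it is negative off the diagonal by injectivity. This gives (b).

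Consider \eqref{eq:wn}, and put $G(\theta)=2\sqrt{p_\theta}$. Then
\[
\ell_N(\theta)-\ell_N(\theta_0)=\sqrt N\,\mathbb W\big(G(\theta)-G(\theta_0)\big)-\tfrac N2\|G(\theta)-G(\theta_0)\|_{L^2}^2,
\]
and the squared norm equals $\|h\|_I^2+O(\|h\|_\sigma^3)$. The maps $\theta\mapsto G(\theta)$ and $(\theta,g)\mapsto D^2G(\theta)[g,g]$, for $\theta\in\cS$ and $g\in E_K$ with $\|g\|_\sigma\le1$, are bounded and Lipschitz from $\|\cdot\|_\sigma$ to $L^2$. Their domains are bounded sets of dimension at most $2K$. By Dudley's entropy bound \cite[\S2.3]{GN}, $\mathbb W$ has a continuous version on their ranges, with supremum $O_P(\sqrt K)$. Now (a) and (b) follow as before.

On $\cA$, (a) gives \eqref{eq:local}, because $K=o(\sqrt N\varepsilon_N)$. On $\cS$, (a) together with \eqref{eq:interp} and \eqref{eq:sieve} gives
\[
\Delta_N(\theta)\le\Big(C\|h\|_\sigma^{3-2/\vartheta}+O_P\big(KJ^{2\omega}/\sqrt N\big)\Big)|u|^2 .
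\]
Here $3-2/\vartheta>0$ and $KJ^{2\omega}/\sqrt N\simeq J^{2d+9-\gamma}\to0$. So for $c_0$ small enough, with high probability $\Delta_N(\theta)\le|u|^2/4$ whenever $\|h\|_\sigma\le c_0$. As $|Y_N|\le r_N/8$ with high probability, \eqref{eq:global} follows for these $\theta$. For the others it follows from (b).
\end{proof}

From now on $Z$ is a standard normal vector in $\R^K$, independent of the data. We shall use the standard bound
\begin{equation}\label{eq:gaussTV}
\|\cN(x,\Sigma)-\cN(0,\Id)\|_{TV}\lesssim|x|+\sqrt K\,\|\Sigma-\Id\|_{\mathrm{op}} .
\end{equation}

\begin{lem}\label{lem:clt}
The total variation distance between the law of $Y_N+\tau_NZ$ and $\cN(0,\Id)$ tends to zero.
\end{lem}

\begin{proof}
By \eqref{eq:gaussTV} we may compare with $\cN(0,(1+\tau_N^2)\Id)$ instead. In the model \eqref{eq:wn} this is the exact law.

For the diffusion data we use Lindeberg's method. We have $Y_N=S_N$, where $S_i=N^{-1/2}\sum_{j\le i}\eta_j$ and $\eta_j$ is a fixed function of $(X_{(j-1)D},X_{jD})$. The $\eta_j$ are martingale differences with covariance $\Id$, and $|\eta_j|\lesssim J^\omega$ by \eqref{eq:sieve}. Let $\zeta_j$ be further independent standard normal vectors. For a Borel set $E$ put
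\[
\Phi_i(x)=\Pr\Big(x+\tau_NZ+N^{-1/2}\sum_{i<j\le N}\zeta_j\in E\Big).
\]
For $r\le3$, the $r$-th derivative of $\Phi_i$ has norm at most $C\tau_N^{-r}$ as a multilinear form, with $C$ absolute. The difference of the two probabilities of $E$ equals
\[
\sum_{i=1}^N\mathbb E\big[\Phi_i(S_{i-1}+N^{-1/2}\eta_i)-\Phi_i(S_{i-1}+N^{-1/2}\zeta_i)\big].
\]

Expand each summand around $S_{i-1}$. The first order terms have mean zero. The third order remainders are $O(\tau_N^{-3}J^{3\omega}N^{-3/2})$, since $K\le J^{2\omega}$. The second order term is
\[
\frac1{2N}\,\mathbb E\big[D^2\Phi_i(S_{i-1})[\eta_i,\eta_i]-\tr D^2\Phi_i(S_{i-1})\big].
\]
Replace $S_{i-1}$ here by $S_{\max(i-l,0)}$, with $l=\lceil\log^2N\rceil$. This costs $O(l\tau_N^{-3}J^{3\omega}N^{-3/2})$. After the replacement the term vanishes if $i\le l$. Otherwise, conditioning on the path up to time $(i-l)D$ and using geometric ergodicity shows that it is $O(N^{-1}\tau_N^{-2}J^{2\omega}e^{-cl})$. In total the difference is
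\[
O\big(l\tau_N^{-3}J^{3\omega}N^{-1/2}\big)=O\big(J^{(9d+27)/2-\gamma}\log^8N\big)=o(1),
\]
uniformly in $E$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lecam}}

We show that each of the two experiments of \S\ref{sec:quad} is asymptotically equivalent to \eqref{eq:normal}. Following Le Cam's approach to parametric models \cite{LC}, we construct a randomised statistic which is nearly Gaussian and nearly sufficient. Let $\hat\theta$ be a measurable maximiser of $\ell_N$ over $\cS$, and put
\[
\tilde\theta=\hat\theta+\tau_N\big(NI_K(\hat\theta)\big)^{-1/2}Z .
\]
This definition does not involve $\theta_0$. Let $\hat u$ and $\tilde u$ be the standardised versions of $\hat\theta$ and $\tilde\theta$.

\emph{The law of $\tilde\theta$.} With high probability $\hat\theta\in\cA$, by \eqref{eq:global}. Comparing \eqref{eq:local} at $\hat u$ and at $u=Y_N$ then gives $|\hat u-Y_N|^2\lesssim\delta_N$. Given the data, $\tilde u$ is normal with mean $\hat u$. Its covariance is $\tau_N^2(\Id+O(\delta_N/r_N^2))$, by \eqref{eq:lip} and the identity $J^{2\omega}\varepsilon_N=\delta_N/r_N^2$. By \eqref{eq:delta} and \eqref{eq:gaussTV}, this conditional law is within $o_P(1)$ of $\cN(Y_N,\tau_N^2\Id)$ in total variation. Lemma~\ref{lem:clt} now gives
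\[
\sup_{\theta_0}\big\|\mathrm{Law}(\tilde\theta)-\cN\big(\theta_0,(NI_K(\theta_0))^{-1}\big)\big\|_{TV}\to0 .
\]
So observing $\tilde\theta$ is asymptotically equivalent to \eqref{eq:normal}.

\emph{Sufficiency of $\tilde\theta$.} Define
\[
q_N(\theta)=\tfrac N2\|\theta-\tilde\theta\|^2_{I(\tilde\theta)},\qquad\mathcal B=\{\theta\in E_K:q_N(\theta)\le r_N^2/8\}.
\]
Both depend on the data only through $\tilde\theta$. By the previous step $|\tilde u-Y_N|=O_P(\tau_N\sqrt K)=o_P(1/r_N)$. In particular $\tilde\theta\in\cA$ with high probability, and then \eqref{eq:lip} gives
\[
q_N(\theta)=\tfrac12\big(1+O(\delta_N/r_N^2)\big)|u-\tilde u|^2 .
\]
It follows that $\theta_0\in\mathcal B\subset\cA$ with high probability, and that $q_N=\frac12|u-Y_N|^2+o_P(1)$ uniformly on $\cA$. With \eqref{eq:local} we obtain
\begin{equation}\label{eq:osc}
\sup_{\mathcal B}(\ell_N+q_N)-\inf_{\mathcal B}(\ell_N+q_N)=o_P(1).
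\end{equation}

Let $\pi$ be any finitely supported prior on $\Theta$. Draw $\theta\sim\pi$, generate the data from $\theta_0=\theta_K$, and let $\pi_N\propto e^{\ell_N(\theta_K)}\pi$ be the posterior. Since $Z$ is independent of $\theta$ and the data,
\[
\mathbb E\,\pi_N(\theta_K\notin\mathcal B)=\Pr(\theta_0\notin\mathcal B)\to0 .
\]
Let $\tilde\pi_N\propto1_{\mathcal B}(\theta_K)e^{-q_N(\theta_K)}\pi$, with $\tilde\pi_N=\pi$ if this measure is zero. By the last display and \eqref{eq:osc}, $\mathbb E\|\pi_N-\tilde\pi_N\|_{TV}\to0$. The convergence is uniform in $\pi$, because all our estimates are uniform in $\theta_0$.

Now consider a loss function with values in $[0,1]$. An observer of $\tilde\theta$ can take the action which is optimal for $\tilde\pi_N$. Its risk exceeds the Bayes risk for the full data by at most $2\,\mathbb E\|\pi_N-\tilde\pi_N\|_{TV}$. On the other hand, $\tilde\theta$ cannot have a smaller Bayes risk than the full data. By Appendix~\ref{app:lecam}, the data and $\tilde\theta$ are asymptotically equivalent. \qed

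\subsection{Proof of Theorem \ref{thm:bvm}}

As explained after \eqref{eq:bias}, we may generate the data from $\theta_0=(\theta_*)_K$. Put $\rho=K\log N$. The prior density is proportional to $\exp(-\rho\|\theta\|_s^2/2)$. In the variable $u$ it is proportional to $\exp(-\frac12u\cdot M_Nu-u\cdot w_N)$, where
\[
M_N=N^{-1}I_K^{-1/2}\Lambda_NI_K^{-1/2},\qquad w_N=N^{-1/2}I_K^{-1/2}\Lambda_N\theta_0 .
\]
We have $|h\cdot\Lambda_N\theta_0|\le\rho\|\theta_0\|_{2s-\sigma}\|h\|_\sigma$ and $\|\theta_0\|_{2s-\sigma}\le RJ^{(2s-\sigma-\beta)_+}$. So \eqref{eq:sieve} gives
\begin{equation}\label{eq:Mw}
\|M_N\|_{\mathrm{op}}\lesssim J^{d+2s+8-2\gamma}\log N,\qquad|w_N|\lesssim\big(J^{d+\omega-\gamma}+J^{d+4+2s-\beta-\gamma}\big)\log N .
\end{equation}
Since $2s\le2\gamma-2-d$ and $\beta>\gamma+2$, it follows that $|w_N|\to0$.

Replacing $\ell_N(\theta)$ by $u\cdot Y_N-|u|^2/2$ turns the posterior into the Gaussian measure
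\[
\Gamma_N=\cN(u_N,C_N),\qquad C_N=(\Id+M_N)^{-1},\quad u_N=C_N(Y_N-w_N).
\]
We compare the two measures using the weight $g(u)=1+|C_N^{-1/2}(u-u_N)|$. With high probability, $g\le N^{C}(1+\|\theta\|_s)$ for a constant $C$.

\emph{Localisation.} Consider the cube in $E_K$ with centre $\theta_0$ and side $N^{-3}$. On it $\|\theta\|_s\le R+1$ and $|u|\le1/r_N$, and so with high probability $\ell_N(\theta)-\ell_N(\theta_0)\ge-2$. The prior density there is at least $(2\pi)^{-K/2}e^{-\rho(R+1)^2/2}$. Hence with high probability
\[
\int e^{\ell_N(\theta)-\ell_N(\theta_0)}d\Pi\ge e^{-C_0\rho},
\]
where $C_0$ does not depend on $R'$.

Under the prior $\rho\|\theta\|_s^2\sim\chi^2_K$, and $\|\theta\|_s>R'$ outside $\cS$. Likelihood ratios have mean one, so for large $N$
\[
\mathbb E\int_{\cS^c}(1+\|\theta\|_s)\,e^{\ell_N(\theta)-\ell_N(\theta_0)}d\Pi=\int_{\cS^c}(1+\|\theta\|_s)\,d\Pi\le e^{-R'^2\rho/10}.
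\]
Choose $R'$ with $R'^2\ge10(C_0+3)$. Apply Markov's inequality on $\cS^c$, and \eqref{eq:global} on $\cS\setminus\cA$, noting that $r_N^2=\rho\log N$. We find that with high probability
\[
\int_{\cA^c}g\,d\Pi(\cdot\,|\,X^{(N)})\le e^{-\rho}.
\]
The same bound holds for $\Gamma_N$, because $|u_N|=o_P(r_N)$ and $C_N\le\Id$.

\emph{Proof of (i).} By \eqref{eq:local} and the localisation, the ratio of the two densities on $\cA$ is $1+O(\delta_N)$. Therefore, with high probability,
\[
\int g\,d\big|\Pi(\cdot\,|\,X^{(N)})-\Gamma_N\big|\lesssim\sqrt K\delta_N=o(K^{-1}).
\]
This bounds the total variation distance. It also shows that the posterior mean $\bar u$ of $u$ satisfies
\begin{equation}\label{eq:mean}
|\bar u-u_N|\le|C_N^{-1/2}(\bar u-u_N)|=o_P(K^{-1}).
\end{equation}
Now (i) follows from \eqref{eq:gaussTV}. We also obtain $|\bar u-C_NY_N|=o_P(1)$.

\emph{Proof of (ii).} Let $\dot F=DF(\theta_*)$ and $V=V_{\theta_*}(F)$. Regard the restriction of $\dot F$ to $E_K$ as a vector, and put $c_N=I_K^{-1/2}\dot F$. Since $\sqrt N\varepsilon_N^2\to0$, Taylor's formula and \eqref{eq:bias} give
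\[
\sqrt N\big(F(\theta)-F(\theta_*)\big)=c_N\cdot u+o(1)\qquad\text{uniformly on }\cA .
\]
Moreover,
\[
c_N\cdot C_Nc_N=\sup_{h\in E_K}\frac{\dot F(h)^2}{\|h\|_I^2+\rho\|h\|_s^2/N}\le\sup_{h\in E_K}\frac{\dot F(h)^2}{\|h\|_I^2}=|c_N|^2 .
\]
By \eqref{eq:lip} the right hand side is at most $V+o(1)$. By the upper bound in Theorem~\ref{thm:info}, both $\|\cdot\|_{I(\theta_*)}$ and $\dot F$ are $L^2$-continuous. So the supremum defining $V$ can be restricted to the span of the $\phi_k$. Testing with a fixed $h$ in this span shows that the left hand side is at least $V-o(1)$. Hence both sides tend to $V$, and the claim for the posterior follows from (i).

Since $0\le C_N\le\Id$, we also have $|c_N-C_Nc_N|^2\le c_N\cdot(\Id-C_N)c_N\to0$. Thus $c_N\cdot\bar u=c_N\cdot(Y_N+\tau_NZ)+o_P(1)$, and Lemma~\ref{lem:clt} gives the claim for the sampling law.

\emph{Proof of (iii).} By Theorem~\ref{thm:info}, the maps $I_K^{-1/2}:\R^K\to H^{-4}$ are uniformly bounded. So it suffices to treat $I_K^{-1/2}C_N^{1/2}Z$ and $I_K^{-1/2}C_NY_N$. Take $4+d/2<t'<t$. The embedding $H^{-4}\subset H^{-t'}$ is Hilbert--Schmidt, and $C_N^{1/2}Z$ and $C_NY_N$ are centred with covariance at most $\Id$. So both sequences have bounded second moments in $H^{-t'}$, and they are tight in $H^{-t}$. The limit is identified by applying (ii) to $F=\langle\cdot,\psi\rangle_{L^2}$ with $\psi\in C_c^\infty$.

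\emph{Proof of (iv).} If $s<\gamma-d-4$, then both quantities in \eqref{eq:Mw} are $o(K^{-1})$. The first claim follows from \eqref{eq:gaussTV}, and \eqref{eq:mean} gives
\begin{equation}\label{eq:fine}
|\bar u-(Y_N+\tau_NZ)|=o_P(K^{-1/2}).
\end{equation}
Put $\|u\|_*=\|I_K^{-1/2}u\|_\infty$. For $0<p<1$ let $\varrho=\varrho_N(p)$ be the $p$-quantile of $\|Z\|_*$. A linear functional dominated by $\|\cdot\|_*$ maps $Z$ to a normal variable which lies in $[-\varrho,\varrho]$ with probability at least $p$. So its Euclidean norm is at most $\varrho/p$, and hence $\|u\|_*\le\varrho|u|/p$ for all $u$. Taking $u=I_K^{1/2}\phi_1$ shows that $\varrho\gtrsim1$. By \eqref{eq:bias} and \eqref{eq:fine},
\[
\sqrt N\|\bar\theta_N-\theta_*\|_\infty=\|Y_N+\tau_NZ\|_*+o_P(\varrho K^{-1/2}).
\]
By \eqref{eq:gaussTV}, a dilation by $1+o(K^{-1/2})$ changes $\cN(0,\Id)$ by $o(1)$ in total variation. So Lemma~\ref{lem:clt} gives $\Pr(\sqrt N\|\bar\theta_N-\theta_*\|_\infty\le\varrho_N(p))\to p$.

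Finally, let $p<1-\alpha<p'$. By the first claim, with high probability $\sqrt N$ times the credible radius lies between $\varrho_N(p)$ and $\varrho_N(p')$. Letting $p,p'\to1-\alpha$ completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:range} and Corollary \ref{cor:umbilic}}

We have $\dot F_\Psi=\int\Psi:\dot A$. In the isotropic model $\dot F_\psi=\int\Psi:\dot A$ for any $\Psi$ with trace $\psi$. So $F_\psi$ is regular as soon as $F_\Psi$ is regular for one such $\Psi$. By Lemma~\ref{lem:twosided}, $F_S$ is regular whenever
\begin{equation}\label{eq:S}
S=\sum_k\nabla e_k\odot\nabla v_k,\qquad v_k\in\cD,
\end{equation}
is a finite sum.

\subsubsection{Sufficiency}

(i) Suppose that $\Psi=\Psi_0+\sg\xi$, and let $\zeta\in C_c^\infty$ equal one on the support of $\Psi$. Then
\[
\Psi=\zeta\Psi=(\zeta\Psi_0-\nabla\zeta\odot\xi)+\sg(\zeta\xi),
\]
and Lemma~\ref{lem:nash}(ii) applies. If $\psi\in H^1$ has compact support, write $\psi=w-\Delta w$ with $w\in H^3(\R^d)$. For $\zeta$ equal to one on the support of $\psi$, the tensor $\zeta(w\,\Id/d-\sg\nabla w)$ has trace $\psi$ and is of the form just treated.

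(ii) Multiplication by a function that does not depend on $t$ near $\partial\cO$ preserves \eqref{eq:bc}. By a partition of unity and (i), we may assume that $\Psi$ is supported in a boundary neighbourhood from Lemma~\ref{lem:jets}. We subtract finite sums \eqref{eq:S} from $\Psi$ until the remainder lies in $H_0^4$. Lemma~\ref{lem:nash}(i) then finishes the proof.

Let $P_i$, $P_{ij}=P_{ji}$ and $P$ be smooth compactly supported functions of $y$. By Lemma~\ref{lem:jets} there are finitely many $w_k\in C_c^\infty$, functions of $y$, such that at $t=0$
\[
\sum_kw_k\,\partial_ie_k=P_i,\qquad\sum_kw_k\,\partial_{ij}e_k=P_{ij},\qquad\sum_kw_k\,\partial_{tt}e_k=P .
\]
For $r=0$ or $r\ge2$ put $v_k=\chi(t)t^rw_k(y)\in\cD$. The resulting $S$ satisfies \eqref{eq:bc}, and
\begin{gather*}
S_{ti}=\tfrac r2t^{r-1}P_i+O(t^{r+1}),\qquad S_{tt}=rt^rP+O(t^{r+1}),\\
S_{ij}=t^r\big(\tfrac12\partial_iP_j+\tfrac12\partial_jP_i-P_{ij}\big)+O(t^{r+1}).
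\end{gather*}
With $r=0$ we can match $\Psi_{ij}(y,0)$. By \eqref{eq:bc} the remainder, again called $\Psi$, satisfies
\begin{equation}\label{eq:order}
\Psi_{ti}=O(t^{r-1}),\qquad\Psi_{tt}=O(t^r),\qquad\Psi_{ij}=O(t^r)
\end{equation}
with $r=2$. If \eqref{eq:order} holds for some $r\ge2$, we choose $P_i$, $P$ and then $P_{ij}$ to match the leading coefficients. Subtracting $S$ gives \eqref{eq:order} for $r+1$. When $r=5$ the remainder lies in $H^4_0$.

(iii) In the isotropic model $n=\nu$. The Euclidean metric in the coordinates \eqref{eq:collar} is then $dt^2+g_{ij}(y,t)\,dy_i\,dy_j$, and
\begin{equation}\label{eq:trace}
\tr\Psi=\Psi_{tt}+g^{ij}(y,t)\Psi_{ij},\qquad g^{ij}(y,t)=g^{ij}(y,0)+2t\,\II^{ij}(y)+O(t^2).
\end{equation}
Given a smooth solution $T$ of \eqref{eq:T}, define near the boundary
\[
\Psi_{ij}=T_{ij}(y),\qquad\Psi_{ti}=0,\qquad\Psi_{tt}=\psi-g^{ij}(y,t)T_{ij}(y).
\]
Then $\tr\Psi=\psi$, and $\Psi_{tt}=O(t^2)$ by \eqref{eq:T}. So \eqref{eq:bc} holds. Glue $\Psi$ to $\psi\,\Id/d$ in the interior with a cut-off, and apply (ii).

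\subsubsection{Necessity}

Suppose that $F=F_\Psi$ or $F=F_\psi$ is regular. Taking $\dot U=0$ in Lemma~\ref{lem:twosided} gives $\dot F^2\lesssim\sum_ke^{-D\lambda_k}[\dot A]_k^2$. By the Riesz representation theorem in a weighted $\ell^2$-sum of copies of $\cD^*$, there are $v_k\in\cD$ with
\[
\dot F=\sum_k\int_\cO\nabla v_k\cdot\dot A\nabla e_k,\qquad\sum_ke^{D\lambda_k}\|v_k\|^2_{H^2}<\infty .
\]
By \eqref{eq:ek} we have $\sum_k\|e_k\|_{C^4}\|v_k\|_{H^2}<\infty$, so the series \eqref{eq:S} converges in $H^1$. The field $\dot A$ ranges over all smooth symmetric fields in the anisotropic model, and over all smooth multiples of $\Id$ in the isotropic model. Hence $\Psi=S$ or $\psi=\tr S$, respectively. This proves necessity in (i), since
\[
S=\sg\Big(\sum_kv_k\nabla e_k\Big)-\sum_kv_k\nabla^2e_k .
\]

Now work in a boundary chart, and let $\|\cdot\|$ be the $L^2$ norm in $y$. For $v\in\cD$ with $\|v\|_{H^2}\le1$, the trace theorem and $v_t(\cdot,0)=0$ give
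\[
\|\nabla v(\cdot,t)\|\lesssim1,\qquad\|v_t(\cdot,t)\|\lesssim t^{1/2},\qquad\|v(\cdot,t)-v(\cdot,0)\|\lesssim t^{3/2}.
\]
Similarly $|\partial_te_k|\lesssim t\|e_k\|_{C^4}$, and the $C^2$ norm in $y$ of $e_k(\cdot,t)-e_k(\cdot,0)$ is $O(t^2\|e_k\|_{C^4})$. For a test function $\varphi(y)$ we have $\int\varphi\,\partial_ie_k\,\partial_jv\,dy=-\int\partial_j(\varphi\,\partial_ie_k)\,v\,dy$. Summing over $k$, we obtain
\begin{equation}\label{eq:slices}
\|S_{ti}(\cdot,t)\|\lesssim t^{1/2},\qquad\|S_{tt}(\cdot,t)\|\lesssim t^{3/2},\qquad\int\varphi\,\big(S_{ij}(\cdot,t)-S_{ij}(\cdot,0)\big)\,dy=O(t^{3/2}).
\end{equation}
If $S=\Psi$ is smooth, \eqref{eq:slices} forces \eqref{eq:bc}. This proves (ii).

For (iii), let $T\in H^{1/2}(\partial\cO)$ be the tangential part of the boundary value of $S$. By \eqref{eq:trace} and \eqref{eq:slices},
\[
\int\varphi\,\psi(\cdot,t)\,dy=\int\varphi\,\big(\tr T+2t\,\II:T\big)\,dy+O(t^{3/2})
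\]
for every test function $\varphi$. This is \eqref{eq:T}. \qed

\subsubsection{Proof of Corollary \ref{cor:umbilic}}

The trace of $T$ can be changed without affecting $\II^\circ:T$. So solving \eqref{eq:T} amounts to solving
\[
2\,\II^\circ:T=\varphi,\qquad\varphi:=\partial_\nu\psi-2\kappa\psi .
\]
Let $x_0$ be an umbilic point, so that $|\II^\circ(x)|\lesssim|x-x_0|$. If $\varphi(x_0)\ne0$, any solution satisfies $|T(x)|\gtrsim|x-x_0|^{-1}$ near $x_0$. For $d\le3$ this rules out $T\in L^2(\partial\cO)$, which proves necessity.

Conversely, suppose that $\varphi$ vanishes at all umbilic points. If $d=2$ or $\cO$ is a ball, then $\varphi\equiv0$ and $T=0$ solves the last display. In the other cases it suffices, by a partition of unity, to find smooth local solutions. Where $\II^\circ\neq0$, take $T=\varphi\,\II^\circ/(2|\II^\circ|^2)$. Near a non-degenerate umbilic point in dimension $d=3$, the two components of $\II^\circ$ in an orthonormal frame are local coordinates on $\partial\cO$. By Taylor's formula, $\varphi$ is a linear combination of them with smooth coefficients, and these coefficients define $T$. \qed

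\appendix

\section{Facts from elliptic theory}\label{app:elliptic}

Let $\theta\in C^9$. We use the following standard results. Their constants are uniform on compact subsets of $C^9$.
\begin{enumerate}
\item For $1<q<\infty$ with conjugate exponent $q'$, the form $\int(\nabla v\cdot A\nabla u+muv)$ defines an isomorphism $W^{1,q}\to(W^{1,q'})^*$; see \cite{AQ}.
\item For $0<\delta<1$ and $0\le j\le7$, the resolvent $\cR:C^{j,\delta}\to C^{j+2,\delta}$ is bounded; see \cite[\S6.7]{GT} and \cite{ADN}.
\item The kernel $p_\theta$ is strictly positive on $\overline\cO\times\overline\cO$, by the parabolic strong maximum principle and Hopf's lemma.
\item For $-4<t<t_1$ we have $\|h\|_{H^t}\lesssim\|h\|_{H^{-4}}^{\vartheta}\|h\|_{H^{t_1}}^{1-\vartheta}$ with $\vartheta=(t_1-t)/(t_1+4)$, provided $t\ge0$; see \cite[\S4.3]{Tr}.
\end{enumerate}

\section{The Le Cam distance}\label{app:lecam}

Let $(P_\theta)$ and $(Q_\theta)$ be experiments with the same parameter set. The deficiency of the first with respect to the second is $\inf_M\sup_\theta\|MP_\theta-Q_\theta\|_{TV}$, where $M$ ranges over randomisations and $\|P-Q\|_{TV}=\sup_E|P(E)-Q(E)|$. The Le Cam distance is the larger of the two deficiencies.

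We use the randomisation criterion \cite[Ch.~2]{LC} in the following form. The Le Cam distance between two sequences of experiments tends to zero if and only if the difference of their Bayes risks tends to zero, uniformly over all finitely supported priors, all finite action spaces and all loss functions with values in $[0,1]$.

\end{document}
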